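\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,left=3.5cm,right=3.5cm,bottom=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\zar}{\mathrm{z}}
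\newcommand{\hen}{\mathrm{h}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator*{\colim}{colim}

\title[Additive higher Chow groups and THH]{Additive higher Chow groups in positive characteristic and topological Hochschild homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

In this note we determine all additive higher Chow groups of smooth algebras in positive characteristic, integrally and for each fixed modulus.
We write $z^q(X|D,\bullet)$ for the cycle complex with modulus of \cite{BS19} and $\CH^q(X|D,n)$ for its homology.

\begin{theorem}\label{mainthm}
Let $R$ be a smooth algebra over a perfect field $k$ of characteristic $p>0$, and let $m\ge1$ and $r\ge0$.
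Put $X=\Spec R[x]$ and $D=\{x^{m+1}=0\}$.
For $w$ prime to $p$, let $s(w)$ be the number of integers $j\ge0$ with $wp^j\le m$.
Then there is an isomorphism in the derived category
\[
	z^{r+1}(X|D,\bullet)\simeq\bigoplus_{1\le w\le m,\ p\nmid w}\bigl(\tau^{\le r}W_{s(w)}\Omega_R^*\bigr)[2r],
\]
natural for flat homomorphisms in $R$.
\end{theorem}

Thus $\CH^{r+1}(X|D,n)$ is the big de Rham--Witt group $\WW_m\Omega_R^{2r-n}$ for $r\le n\le 2r$, and is zero otherwise.
For $m=1$, the right side of the theorem is the $r$-th graded piece of the Bhatt--Morrow--Scholze filtration on topological Hochschild homology, and
\[
	\bigoplus_q\CH^q(\A^1_R|\,2\{0\},n)\simeq\THH_n(R).
\]
In particular, the B\"okstedt periodicity classes are accounted for by algebraic cycles.
For general $m$ one obtains topological restriction homology.

Additive higher Chow groups were introduced by Bloch and Esnault \cite{BE03} and developed in \cite{Ru07,KL08,Pa09}, in the hope that they would be the motivic cohomology for the relative $K$-theory $K(X,D)$.
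Binda and Saito extended the definition to arbitrary divisors.
Iwasa and Kai \cite{IK} confirmed the expectation for $K_0$, up to bounded torsion, whenever $X$ is regular and $D$ has an affine neighborhood.
In higher degrees, the known computations concern the Milnor range $n=r$.
There the groups were found by Bloch--Esnault and R\"ulling \cite{BE03,Ru07} for fields and by Krishna--Park \cite{KP21} for regular local rings, and Gupta--Krishna \cite{GK21} compared them with relative $K$-groups as pro-groups in $m$.
Outside this range, Park \cite{Pa09} constructed a regulator on $1$-cycles in characteristic zero.
We know of no earlier computation with $n>r\ge1$ in positive characteristic.
Theorem \ref{mainthm} shows that the expectation fails for every fixed $m$: the groups are too small to form a spectral sequence converging to $K_*(X,D)$, already in degree two (Theorem \ref{thm:nospectral}).
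We do not treat other divisors, and our comparison with $\THH$ and $\TR$ concerns graded pieces and homotopy groups, not spectra.

The proof goes as follows.
In \S\ref{S:cycle} we express the cycle complex by the motivic cohomology of a localization of $R[x,t_1,\dotsc,t_n]$.
This localization is defined by the vertex of a singular toric cone, the cone over a cube.
In \S\ref{S:subdivision}, which contains the main idea, we cut the cube into small pieces by finite correspondences.
This allows us to argue as if the cone were smooth, and so to replace motivic cohomology by logarithmic forms.
In \S\ref{S:forms} we pass from rational to formal logarithmic forms.
In \S\ref{S:proof} we identify the latter with de Rham--Witt forms of bounded degree in the $t_i$, whose cubical homology can be computed.

\subsection*{Convention}
We keep the notation of Theorem \ref{mainthm}, and put $N=m+1$ and $q=r+1$.
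We may and do assume that $R$ is a domain.
Presheaves on smooth $k$-schemes are extended by colimits to limits of smooth affine schemes along \'etale maps.
Cohomology is Nisnevich cohomology, computed by complexes of presheaves with transfers.
When we choose a general point of an affine space and $k$ is finite, it is understood that we pass to two extensions of $k$ of coprime degrees and take norms.

We write $\Box^n=\Spec k[t_1,\dotsc,t_n]$, and $\partial_i^0,\partial_i^1$ for the restrictions to the faces $t_i=0,1$.
For a cubical group or complex $M$, we denote by $|M|$ the total complex of $n\mapsto\bigcap_i\ker(\partial_i^0|M(n))$ with differential $\sum(-1)^i\partial_i^1$.
It is isomorphic to the complex of chains modulo degenerate ones.
A \textit{normalized cycle} is an element all of whose faces vanish.
Suppose that $M$ is a cubical group on which the multiplication $\Box^2\to\Box^1$ also acts.
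Then every homology class is represented by a normalized cycle, and such a cycle of degree $n$ is a boundary if and only if it is the face $\partial^1_{n+1}$ of an element whose other faces vanish \cite[Lemma 1.6]{Le09}.

\section{A presentation of the additive cycle complex}\label{S:cycle}

\subsection*{Admissible polynomials}

\begin{notation}
Let $B_n=R[t_1,\dotsc,t_n]$.
The \textit{weight} of a monomial $x^wt^\lambda$ is $(w,\lambda)$.
Let $A_n\subset B_n[x]$ be the $R$-span of the monomials with $N\lambda_i\le w$ for all $i$.
It is graded by $w$, and $\fm_n$ denotes its part of positive degree.
As in \cite[\S4]{BS19}, the elements of $1+\fm_n$ are called \textit{admissible polynomials}.
\end{notation}

\begin{definition}[Binda--Saito]
An integral closed subscheme $W$ of $X\times\Box^n$ satisfies the \textit{modulus condition} if the inequality $N\{x=0\}\le\sum_i\{t_i=\infty\}$ holds on the normalization of its closure in $X\times(\mathbb{P}^1)^n$.
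Let $z^q(X|D,n)$ be the free abelian group on those $W$ of codimension $q$ which satisfy this condition and meet all faces properly.
The complex associated to this cubical group is $z^q(X|D,\bullet)$.
\end{definition}

\begin{lemma}\label{lem:admissible}
$W$ satisfies the modulus condition if and only if some admissible polynomial vanishes on $W$.
\end{lemma}
\begin{proof}
The inequality can be tested on valuation rings, and the closure of $W$ is proper over $X$.
So the condition fails if and only if $k(W)$ has a valuation $v$, non-negative on $R[x]$, with $Nv(x)>\sum_i\max(0,-v(t_i))$.
This says that $v$ is positive on $x$ and on the $x^Nt^\lambda$ with $\lambda\in\{0,1\}^n$, which generate the $R$-algebra $A_n$.
Such a valuation exists if and only if $\fm_n$ generates a proper ideal in the image of $A_n\to k(W)$.
\end{proof}

\subsection*{The moving lemma}

We define a cubical complex by
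\[
	M(n):=\colim_{g\in1+\fm_n}R\Gamma_{V(g)}(X\times\Box^n,\Z(q))[2q].
\]
If $Z$ has codimension $\ge q$ in a smooth scheme $Y$, then $R\Gamma_Z(Y,\Z(q))[2q]$ is the group of codimension $q$ cycles supported on $Z$, compatibly with pull-backs.
Hence Lemma \ref{lem:admissible} gives a cycle class morphism $\mathsf{cyc}\colon z^q(X|D,\bullet)\to|M|$.

\begin{theorem}\label{thm:moving}
The morphism $\mathsf{cyc}$ is a quasi-isomorphism.
\end{theorem}

\begin{construction}
Let $\Delta^l$ be the algebraic $l$-simplex and $v$ the coordinate of $\A^q$.
Let $z(n,l)$ be the group of codimension $q$ cycles on $X\times\Box^n\times\Delta^l\times\A^q$ whose components $Z$ satisfy the following.
\begin{enumerate}[(a)]
\item $Z$ meets all products of a face of $\Box^n$ and a face of $\Delta^l$ properly.
\item Some $g\in1+\fm_n$ vanishes on $Z\cap\{v=0\}$.
\end{enumerate}
Take the cycle class with supports and restrict it to $\{v=0\}$.
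By homotopy invariance, this gives a morphism $z(n,\bullet)\to M(n)$, functorial in $n$.
Its composite with the flat pull-back $z^q(X|D,n)\to z(n,\bullet)$ is $\mathsf{cyc}$.
\end{construction}

Theorem \ref{thm:moving} is therefore a consequence of the next two lemmas.
The perturbation by a high power of $x$ in the first one is borrowed from \cite{Ka21}.

\begin{lemma}\label{lem:move1}
For each $l$, the pull-back $z^q(X|D,\bullet)\to|z(\bullet,l)|$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
It suffices to construct homotopies on finitely generated subcomplexes.
Let $u=t_{n+1}$ be a new cubical coordinate.
First pull back along $\delta\mapsto u\delta+(1-u)\delta_0$, where $\delta$ is the coordinate of $\Delta^l$ and $\delta_0$ is a general point.
Condition (b) is preserved, with the same $g$.
Condition (a) holds over $u=1$, where the map is the identity.
It holds over $u\ne1$ and over $u=0$ because there the map is smooth as a function of $\delta_0$.
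At $u=0$ we get the restriction to $\delta_0$.
Hence $|z(\bullet,0)|\to|z(\bullet,l)|$ is a quasi-isomorphism.

Now let $l=0$, and pull back along $h\colon v\mapsto uv+(1-u)x^Kv_0$, with $K$ large and $v_0$ general.
Let $Z$ and $g$ be as in (b).
After replacing $g$ by a power, we have $g=\sum v_ib_i(v)$ on $Z$ for some $b_i\in B_n[x,v]$.
So $h^{-1}Z\cap\{v=0\}$ is contained in the zero locus of
\[
	g-\sum v_i'b_i(v'),\qquad v'=(1-u)x^Kv_0.
\]
The sum is divisible by $x^K$, and its degrees in the $t_i$ and in $u$ are bounded independently of $K$.
So this polynomial is admissible for $K\gg0$, which gives (b).
Condition (a) is clear over $u\ne0$.
Over $u=0$ the pull-back misses $\{x=0\}$, and on $\{x\ne0\}$ it meets the faces properly for general $v_0$.
We have deformed the identity to the restriction to $\{v=x^Kv_0\}$, which takes values in $z^q(X|D,\bullet)$ and is left inverse to the pull-back.
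\end{proof}

\begin{lemma}\label{lem:move2}
For each $n$, the morphism $z(n,\bullet)\to M(n)$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Put $Y=X\times\Box^n$.
Define $z'(l)\supset z(n,l)$ by imposing (a) only for the faces of $\Delta^l$.
Our morphism extends to $z'(\bullet)$.
For a general linear map $\phi\colon\A^q\to\A^n$, pull back along $t\mapsto t+u\phi(v)$, $u\in\Delta^1$, and triangulate $\Delta^l\times\Delta^1$.
This preserves (b).
Where $u\ne0$ and $v\ne0$ it is a general translation in $t$, and the locus $\{v=0\}$ has codimension $q$.
So this homotopy preserves both $z'(\bullet)$ and $z(n,\bullet)$, and at $u=1$ it carries a given finitely generated subcomplex of the former into the latter.
Hence $z(n,\bullet)\simeq z'(\bullet)$.

Fix $W=V(g)$, and let $z'_W\subset z'(\bullet)$ be defined by (b) for this $g$.
It contains Bloch's complex $z''_W$ of cycles supported on $W\times\A^q$.
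The morphism $z''_W\to R\Gamma_W(Y,\Z(q))[2q]$ is a quasi-isomorphism by homotopy invariance and \cite[Theorems 3.2.1 and 7.1.1]{Le08}.
It remains to see that $z'_W/z''_W$ is acyclic.

Let $z_0$ be the subcomplex of Bloch's complex of $(Y\setminus W)\times\A^q$ formed by the cycles which miss $\{v=0\}$.
It is contracted by $v\mapsto uv$.
The quotient $z'_W/z''_W$ is the subcomplex of $z_0$ formed by the cycles whose closures over $Y$ meet the faces properly.
By the moving lemma of Bloch and Levine (\cite{Bl94}, \cite[Theorem 1.9]{Le01}; see also the proof of \cite[Theorem 3.2.1]{Le08}), this condition on closures defines a quasi-isomorphic subcomplex of Bloch's complex.
More precisely, for each finite set of cycles the deformation and the homotopy are integral linear combinations of pull-backs along $k$-morphisms between simplices.
Such pull-backs preserve the property of missing $\{v=0\}$.
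Hence $z'_W/z''_W\simeq z_0\simeq0$.
\end{proof}

\subsection*{Localization in $R$}

The module structure below is due to Krishna and Park \cite{KP16} for $p\neq2$, and the localization argument follows Vorst \cite{Vor79}.

\begin{proposition}\label{prop:witt}
The group $H(R)=\CH^q(X|D,n)$ is a $\WW_m(R)$-module, and $H(R_f)=H(R)[1/[f]]$ for $f\in R$.
In particular, $H(R)$ is killed by a power of $p$.
\end{proposition}
\begin{proof}
We use $|M|$.
A monic polynomial $\chi\in R[T]$ acts on $M$ by the finite correspondence $x\mapsto Tx$, $\chi(T)=0$.
This is an action of the ring of finite correspondences from $\Spec R$ to the multiplicative monoid $\A^1$.
This ring maps onto $\WW_m(R)=(1+xR[x]/x^N)^\times$ by $\chi\mapsto x^{\deg\chi}\chi(1/x)$.
The kernel is generated by the polynomial $T$ and by the differences of two polynomials $\chi,\chi'$ of the same degree $d$ whose coefficients agree in degrees $>d-N$.
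The polynomial $T$ acts by zero, because $V(g)$ misses $\{x=0\}$.

For $\chi$ and $\chi'$, consider $\chi_u=(1-u)\chi+u\chi'$.
In the norm of $g(Tx)$, the coefficient of $x^w$ is symmetric and homogeneous of degree $w$ in the roots of $\chi_u$.
So it has degree $\le w/N$ in $u$, and also in each $t_i$.
Thus the norm is admissible, and $\chi_u$ defines a homotopy between the actions of $\chi$ and $\chi'$.

The element $[f]$ acts by $x\mapsto fx$.
It kills cohomology with supports in $V(g,f)$, since $g(fx)\equiv1\bmod f$.
So after inverting $[f]$ we may replace $X$ by $\Spec R_f[x]$, keeping the same polynomials $g$.
Finally, if $g$ is admissible over $R_f$, then $g(f^ax)$ is admissible over $R$ for $a\gg0$.
\end{proof}

\section{Subdivision of the cube}\label{S:subdivision}

In this section and the next, $R$ is a local ring of a smooth $k$-scheme.

Let $\cK_q=\cH^q(\Z(q))$ be the unramified Milnor $K$-sheaf, and let $\nu_q$ be the sheaf of \textit{logarithmic} $q$-forms, i.e., closed forms fixed by the Cartier operator $C$.
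By \cite{GL00}, $\cK_q$ has no $p$-torsion, $\cK_q/p=\nu_q$ and $\Z(q)/p\simeq\nu_q[-q]$.
The letter $\cG$ stands for $\cK_q$ or $\nu_q$, and $\cG_{-a}$ for $\cK_{q-a}$ or $\nu_{q-a}$.
These are homotopy invariant sheaves with transfers.
By \cite{Vo00}, their cohomology is homotopy invariant and vanishes in positive degrees on semilocal schemes.
For a smooth principal divisor $E\subset Y$, there is a Gysin triangle $R\Gamma(Y,\cG)\to R\Gamma(Y\setminus E,\cG)\to R\Gamma(E,\cG_{-1})$.

\subsection*{Polytopes and correspondences}

\begin{notation}\label{not:polytope}
A \textit{polytope} is the convex hull $P$ of a non-empty finite subset of $\mathbb{Q}^n_{\ge0}$.
\begin{enumerate}[(1)]
\item $A_P\subset B_n[x]$ is the $R$-span of the monomials $x^wt^\lambda$ with $\lambda\in wP$, and $\fm_P$ is its part of positive degree.
For the cube $Q^n=[0,1/N]^n$ we have $A_{Q^n}=A_n$.
\item $A_P^\zar$ is the local ring $(1+\fm_P)^{-1}A_P$, and $A_P^\hen$ is its henselization along $\fm_P$.
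The symbol $\star$ stands for $\zar$ or $\hen$.
We use the same notation for other graded $R$-algebras.
\item For a semilocal ring $S$, we write $S\langle j\rangle$ for the semilocalization of $S[y_1,\dotsc,y_j]$ at the points $y\in\{0,1\}^j$ over the closed points of $S$.
It is cubical in $j$.
\item We set $\cO_P^{\star,j}=B_n[x]\otimes_{A_P}A_P^\star\langle j\rangle$ and
\[
	\cF_\cG^{\star,j}(P):=\cone\bigl(R\Gamma(R\langle j\rangle[t,x],\cG)\to R\Gamma(\cO_P^{\star,j},\cG)\bigr).
\]
\end{enumerate}
\end{notation}

By homotopy invariance, $\cF(P)=\cF_\cG^{\star,j}(P)$ is also the fiber of the restriction of $R\Gamma(\cO_P^{\star,j},\cG)$ to $\{x=0\}$.
It is covariant for inclusions of polytopes.
The ring map in (4) is ind-\'etale, and it is an isomorphism modulo $\fm_P$.
By excision, $\cF(P)$ does not change if we remove a closed subset of $V(\fm_P)$ from both schemes.
In particular we may invert $x$.
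We may also invert $t_i$ whenever $P$ is \textit{positive in $t_i$}, i.e., the $i$-th coordinate is positive on $P$.
In that case $\partial_i^0$ is zero on $H^*\cF(P)$.

\begin{construction}\label{constr:corr}
Let $P\subset\mathbb{R}^n$ and $P'\subset\mathbb{R}^{n'}$ be polytopes.
Let $U\subset\Box^{n'}$ be obtained by inverting some coordinates in which $P'$ is positive.
A \textit{correspondence} from $P'$ to $P$ is a finite flat $U$-scheme $\Gamma$ with functions $\xi,\tau_1,\dotsc,\tau_n$ such that $(\xi x)^w\tau^\lambda$ is integral over $A_{P'}$ for every monomial $x^wt^\lambda$ of $A_P$.

Let $\tilde A\subset\cO(\Gamma)\otimes_kR[x]$ be generated by $A_{P'}$ and these elements.
It is graded and finite over $A_{P'}$, with $\tilde A_0=R$.
Hence $\tilde A\otimes_{A_{P'}}A_{P'}^\star\langle j\rangle=\tilde A^\star\langle j\rangle$, and this ring receives a map from $A_P^\star\langle j\rangle$.
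So the substitution $(x,t)\mapsto(\xi x,\tau)$ defines a finite correspondence from the part of $\Spec\cO_{P'}^{\star,j}$ over $U$ to $\Spec\cO_P^{\star,j}$.
We obtain
\[
	\Gamma^*\colon H^i\cF(P)\to H^i\cF(P').
\]
This operator depends only on the cycle of $\Gamma$ in $U\times\A^{1+n}$, and is additive in it.
It is compatible with shrinking $U$, with inclusions of polytopes and with restriction to the faces meeting $U$.
It is functorial in $j$ and $\cG$.
\end{construction}

\begin{definition}
A \textit{coefficient system} is a subquotient $\cH$ of one of the functors $P\mapsto H^i\cF_\cG^{\star,j}(P)$ which is killed by $p$ and inherits all the operators $\Gamma^*$.
\end{definition}

Inclusions of polytopes, and the faces, degeneracies and multiplications of the cubes, are special cases of correspondences.
So $\cH(Q^\bullet)$ is a cubical group whose homology can be computed with normalized cycles.

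\subsection*{Tame simplices}

\begin{definition}
A simplex $\Sigma\subset\mathbb{R}^n_{\ge0}$ is \textit{tame} if the cone $\{(w,\lambda):\lambda\in w\Sigma\}$ is given by $f_0,\dotsc,f_n\ge0$, where the $f_i$ are integral linear forms which are independent modulo $p$, and if each $\lambda_i$ is either one of these forms or positive on $\Sigma$.
\end{definition}

The next lemma is a variant of the rational contractibility of Suslin \cite{Su03}, and is proved by the method of \cite{Le08}.

\begin{lemma}\label{lem:semilocal}
Let $S$ be a filtered colimit of semilocal rings of smooth affine $k$-schemes along local \'etale maps, and let $a\ge1$.
Then $|\nu_a(S\langle\bullet\rangle)|$ is acyclic.
\end{lemma}
\begin{proof}
We may assume that $S$ is itself such a semilocal ring.
Let $c(j,l)$ be the group of codimension $a$ cycles on $\Spec S\langle j\rangle\times\Delta^l$ which meet properly all products of faces, as well as their fibers over the closed points of $S$.
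By Chow's moving lemma for smooth affine schemes \cite[Theorem 2.6.2]{Le06}, $c(j,\bullet)$ computes the higher Chow groups of $S\langle j\rangle$.
So $c(j,\bullet)/p\simeq\nu_a(S\langle j\rangle)[a]$, and it suffices to show that $|c(\bullet,l)|$ is acyclic for each $l$.
As in Lemma \ref{lem:move1}, the homotopy $\delta\mapsto y_{j+1}\delta+(1-y_{j+1})\delta_0$ deforms a cycle to its restriction to a general point $\delta_0\in\Delta^l$.
This restriction meets the closed points of $S\langle j\rangle$ properly.
Since $a\ge1$, it is empty.
\end{proof}

\begin{lemma}\label{lem:tame}
Let $\Sigma$ be a tame simplex.
\begin{enumerate}[label={\upshape(\roman*)}]
\item $H^i\cF_\cG^{\star,j}(\Sigma)\otimes\Z_{(p)}=0$ for $i\ne0$.
\item The cubical group $j\mapsto H^0\cF_{\nu_q}^{\star,j}(\Sigma)$ is acyclic.
\end{enumerate}
\end{lemma}
\begin{proof}
Invert $x$ and all $t_i$ in which $\Sigma$ is positive.
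Then $\Spec B_n[x]$ becomes an open toric subscheme $T$ of $\Spec A_\Sigma$.
The assignment $x^wt^\lambda\mapsto\prod u_i^{f_i(w,\lambda)}$ makes $R[u]=R[u_0,\dotsc,u_n]$ finite over $A_\Sigma$, of generic degree prime to $p$.
The inverse image of $T$ is obtained by inverting a product $u_I$ of some of the $u_i$, and it is flat over $T$.
By transfer, $\cF(\Sigma)\otimes\Z_{(p)}$ is a direct summand of
\[
	\cone\bigl(R\Gamma(R\langle j\rangle[u][1/u_I],\cG)\to R\Gamma(R[u]^\star\langle j\rangle[1/u_I],\cG)\bigr)\otimes\Z_{(p)}.
\]
By the Gysin triangles, this cone is an iterated extension of groups
\[
	\cG_{-a}(R[u']^\star\langle j\rangle)/\cG_{-a}(R\langle j\rangle)
\]
placed in degree zero, where $u'$ is a subset of the variables.
All this is functorial in $j$.
We get (i) at once.
For (ii), these quotients vanish if $a\ge q$, and are acyclic in $j$ by Lemma \ref{lem:semilocal} if $a<q$.
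\end{proof}

\subsection*{The subdivision}

The rest of this section is devoted to the following theorem.

\begin{theorem}\label{thm:subdivision}
If a coefficient system $\cH$ vanishes on all tame simplices, then $|\cH(Q^\bullet)|$ is acyclic.
\end{theorem}

\begin{lemma}\label{lem:lattice}
Let $c>(N+1)^2$ be a prime and $H\subset\mathbb{F}_c^2$ a line other than $0\times\mathbb{F}_c$.
Then $H$ is generated by a pair of integers $(i,e)$ with
\[
	0<Ni\le c,\qquad0<Ni+e\le c,\qquad|e|\le\sqrt c.
\]
\end{lemma}
\begin{proof}
By the pigeonhole principle, $H$ has a generator $(i_0,e_0)$ with $0<i_0\le\sqrt c$ and $|e_0|\le\sqrt c$.
If $Ni_0+e_0>0$, we are done.
Otherwise $e_0\le-Ni_0$.
Put $b=\lfloor c/|e_0|\rfloor$ and $(i,e)=(bi_0,be_0+c)$.
Then $i>0$, $0\le e<\sqrt c$ and $Ni+e\le c$.
As $N\ge2$, we have $i\not\equiv0\bmod c$.
\end{proof}

\begin{construction}
Fix a prime $c>(N+1)^2$ different from $p$.
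For a line $H$ as in Lemma \ref{lem:lattice}, let $\gamma_H$ be the covering $\{z^c=t\}$ of $\{t\ne0\}$ with $(\xi,\tau)=(z^i,z^e)$.
The $c$-th power of $(\xi x)^w\tau^\lambda$ is $x^{cw}t^{iw+e\lambda}$.
So $\gamma_H$ is a correspondence from $I_H$ to $Q^1$, where $I_H\subset(0,1/N]$ is the interval with end points $i/c$ and $(Ni+e)/Nc$.

For $H=0\times\mathbb{F}_c$ we take $(i,e)=(0,1)$.
Then $\gamma_H$ is defined over the whole of $\Box^1$, and $I_H=[0,1/Nc]$.
Finally, let $\gamma'$ be the covering $\{z^c=t,\ \tau^c=1\}$ of $\{t\ne0\}$ with $\xi=z$.
It is a correspondence from the point $\{1/c\}$ to $Q^1$.
All these intervals lie in $Q^1$ and have length at most $1/\sqrt c$.

Let $\pi^{(a)}$ be the operator obtained by applying $c^{-1}(\sum_H\gamma_H-\gamma')$ in the variable $t_a$, and put $\pi=\pi^{(1)}\dotsm\pi^{(n)}$.
It acts on $\cH(Q^n\times P)$ for any polytope $P$.
\end{construction}

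\begin{lemma}\label{lem:pi}
\leavevmode
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\pi$ is a linear combination of operators which factor, functorially in $P$, through the map $\cH(I\times P)\to\cH(Q^n\times P)$ for a box $I\subset Q^n$ with sides $\le1/\sqrt c$.
\item $\pi$ commutes with all faces, and induces the identity on the homology of $|\cH(Q^\bullet)|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) holds by construction.
The fiber of $\gamma_H$ over $t=1$ is the subgroup of $\mu_c^2$ given by $H$, and that of $\gamma'$ is $\mu_c^2$.
The $c+1$ lines cover each non-zero point once and the origin $c+1$ times.
So the fiber of $\sum\gamma_H-\gamma'$ is $c$ times the point $(\xi,\tau)=(1,1)$.
Over $t=0$ only $H=0\times\mathbb{F}_c$ contributes, since the other intervals are positive, and it gives $c$ times the point $(1,0)$.
Thus $\partial_a^\varepsilon\pi^{(a)}=\partial_a^\varepsilon$ for $\varepsilon=0,1$.
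The faces in the other variables commute with $\pi^{(a)}$, so $\pi$ commutes with all faces.

Let $\alpha\in\cH(Q^n)$ be a normalized cycle.
In each of the correspondences making up $1-\pi^{(a)}$, replace $\tau_a$ by $u\tau_a$, where $u=t_{n+1}$.
Applying the result to $\alpha$, we get an element of $\cH(Q^{n+1})$.
Its face $u=1$ is $\alpha-\pi^{(a)}\alpha$.
Its faces $t_a=0,1$ vanish by the above computation, and its remaining faces vanish because $\alpha$ is normalized.
Hence $\pi^{(a)}\alpha$ is a normalized cycle homologous to $\alpha$.
\end{proof}

If $p$ divides $N$, a small box at a corner of $Q^n$ need not lie in a tame simplex inside $Q^n$.
The next lemma gets around this by a homotopy in auxiliary variables.

\begin{lemma}\label{lem:shear}
Let $\cH$ be as in Theorem \ref{thm:subdivision}.
Let $\theta\in Q^n$, $l\ge0$ and $0<\epsilon'\le1/N$, with $\epsilon'$ rational.
Then there exist a box $I$ which is a neighborhood of $\theta$ in $Q^n$, and $0<\epsilon\le\epsilon'$, such that
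\[
	|\cH(I\times[0,\epsilon]^\bullet)|\to|\cH(Q^n\times[0,\epsilon']^\bullet)|
\]
is zero on $H_l$.
\end{lemma}
\begin{proof}
Let $J=\{i:\theta_i=1/N\}$.
Put $\mu_i=w-N\lambda_i$ for $i\in J$, and put $\mu=\sum_J\mu_i$ and $a=\prod_Jt_i^{-1}$.
Let $\sigma$ be the substitution
\[
	x^wt^\lambda\mapsto a^{p\mu}x^wt^\lambda.
\]
It acts on polytopes in $\mathbb{R}^{n+l}$ by an affine map which fixes $(\theta,0)$.
This map replaces $\mu_i$ by $\mu_i+pN\mu$ for $i\in J$, and leaves the other coordinates alone.

\smallskip\noindent\textit{A tame simplex.}
We choose $n+l+1$ integral linear forms, independent modulo $p$.
We use the fact that, in any lattice, the vectors in a given class modulo $p$ have dense directions.
First take the coordinates $\lambda_i$ which vanish at $(\theta,0)$.
Next take $|J|$ integral forms in the $\mathbb{Q}$-span of the $\mu_i$, with directions close to those of $2|J|\mu_i-\mu$.
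Away from its apex, the cone $\{2|J|\mu_i\ge\mu\text{ for all }i\in J\}$ in $\mathbb{R}^J$ lies in the interior of the orthant $\{\mu_i\ge0\}$, and contains in its interior the image of the orthant under $\sigma$.
Both properties survive a small perturbation.
Lastly, take forms which are positive at $(\theta,0)$ and which cut out, together with the previous ones, a small simplex $\Sigma$.
Then $\Sigma$ is tame and lies in $Q^n\times[0,\epsilon']^l$.
It contains $\sigma(I\times[0,\epsilon]^l)$ if $I$ and $\epsilon$ are small.
Hence
\[
	\sigma^*\colon\cH(I\times[0,\epsilon]^l)\to\cH(Q^n\times[0,\epsilon']^l)
\]
is zero.

\smallskip\noindent\textit{A homotopy.}
Let $u$ be a new coordinate, and let $\Gamma$ be defined by
\[
	(1-u)(z-a)^p+u(z-a^p)(z-1)^{p-1}=0.
\]
This polynomial in $z$ is monic with constant term $(-a)^p$, so $z$ is a unit.
Put $\xi=z^{|J|}$, $\tau_i=z^{-N}t_i$ for $i\in J$, and $\tau_i=t_i$ otherwise.
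Then $x^wt^\lambda$ is sent to $z^\mu x^wt^\lambda$.
For weights over $I$ we have $0\le\mu\le\eta w$, where $\eta$ tends to $0$ as $I$ shrinks.
The $b$-th elementary symmetric function of the conjugates of $z^\mu$ is a polynomial of degree $\le pb\mu$ in $a$ and $\le b\mu$ in $u$.
Hence $\Gamma$ is a correspondence from $I'\times[0,\epsilon]^l\times[0,\eta]$ to $I\times[0,\epsilon]^l$, where $I'$ is obtained from $I$ by lowering the left end points by $p\eta$ in the directions $J$.
For small $I$, we have $\eta\le\epsilon'$, and $I'$ lies in $Q^n$ and is positive in these directions.

The cycle of $\Gamma$ is $p\{z=a\}$ over $u=0$, and $\{z=a^p\}+(p-1)\{z=1\}$ over $u=1$.
As $\cH$ is killed by $p$, these act by $0$ and $\sigma^*-1$.
So for a normalized cycle $\alpha$ of degree $l$, the element $\Gamma^*\alpha$ has boundary $\pm\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:subdivision}]
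For rational $0<\epsilon\le1/N$, let $T_\epsilon$ be the total complex of the bicubical group $(n,l)\mapsto\cH(Q^n\times[0,\epsilon]^l)$, filtered by $n$.
It contains $|\cH(Q^\bullet)|$ as the row $l=0$.
The inclusions $Q^n\times[0,\epsilon]^l\subset Q^{n+l}$ give a retraction onto this row.

Fix $d$ and $\epsilon'$.
We claim that, for $\epsilon$ small and $c$ large, $\pi\colon T_\epsilon\to T_{\epsilon'}$ is zero on the $l$-th homology of the $n$-th column for all $n,l\le d$.
Indeed, $Q^n$ is compact, so Lemma \ref{lem:shear} holds with a single $\epsilon$ for all sufficiently small boxes in $Q^n$.
Now the claim follows from Lemma \ref{lem:pi} (i).

Such a map lowers the filtration on $H_d$ by one.
So there is a composite $T_{\epsilon_0}\to\dotsb\to T_{\epsilon_{d+1}}$ of $d+1$ maps $\pi$, with varying $c$, which is zero on $H_d$.
By Lemma \ref{lem:pi} (ii), it restricts to the identity on the direct summand $H_d|\cH(Q^\bullet)|$.
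\end{proof}

\section{Rational and formal logarithmic forms}\label{S:forms}

\begin{notation}
Write $\cO_n^{\star,j}$ for $\cO_{Q^n}^{\star,j}$.
Let $L_j^\star(n)$ be the group of logarithmic $q$-forms on $\cO_n^{\star,j}$ which restrict to zero on $\{x=0\}$ and on each $\{y_i=0\}$.
Thus $L_0^\star(n)=H^0\cF^{\star,0}_{\nu_q}(Q^n)$.

Give $dx$ and $dt_i$ the weights of $x$ and $t_i$.
Let $\Lambda(n)\subset\Omega^q_{B_n[x]}$ be the sum of the components of weight $(w,\lambda)$ with $w>0$ and $N\lambda_i\le w$ for all $i$.
Let $\hat\Lambda(n)$ be their product, and $\hat L(n)\subset\hat\Lambda(n)$ the group of closed forms fixed by $C$.
\end{notation}

The aim of this section is the following.

\begin{theorem}\label{thm:formal}
Expansion in powers of $x$ induces a quasi-isomorphism $|L_0^\zar|\to|\hat L|$.
\end{theorem}

\subsection*{Passing to the henselization}

\begin{lemma}\label{lem:trace}
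For $j\ge1$, the morphism $|L_j^\zar|\to|L_j^\hen|$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
Write $A=A_n^\zar$, $\fm=\fm_n$, $S=A\langle j-1\rangle$ and $y=y_j$.
The ring $A_n^\hen$ is a filtered union of local rings of algebras $\bar A=A[z]/(f)$, with $f$ monic and $f'$ invertible at the chosen point.
Here the reduction of $f$ modulo $\fm$ has a simple root in $R$, so $\bar A/\fm\bar A=R\times R'$.
We call the first factor \textit{good} and the second \textit{bad}.
We use the same words for the induced decompositions modulo $\fm^N$ and over $A_n^\hen$.
For an $A$-algebra $E$, put $\bar E=\bar A\otimes_AE$.

\smallskip\noindent\textit{A trace operator.}
Let $\omega\in L_j^\hen(n)$.
It is defined on $B_n[x]\otimes_{A_n}\bar S[y,1/h]$, for some $\bar A$ and some $h\in\bar S[y]$ such that $h(0)$ and $h(1)$ are units at the good maximal ideals.
We may assume that $f'$ divides $h$.
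We may also assume that the vanishing conditions defining $L_j^\hen$, and any given identities for the faces of $\omega$, already hold on this ring.
Put $h_0=h(0)$.
For a large integer $K$, choose $\psi\in\bar S$ which modulo $\fm^N$ is $h_0^{-K}$ on the good factor and $0$ on the bad one.
Put $\phi=h_0^K\psi$.

Then $h(\phi y)=h_0h_1$ with $h_1\equiv1\bmod\psi$.
The element $h_1$ is a unit of $\overline{A\langle j\rangle}$, since it reduces to $1$ at the bad maximal ideals and to $h/h_0$ at the good ones.
So the substitution $y\mapsto\phi y$ gives a logarithmic form $\omega(\phi y)$ on $\bar\cO[1/h_0]$, where $\cO=\cO_n^{\zar,j}$.
This algebra is \'etale over $\cO$.
Since $\omega$ vanishes on $\{y=0\}$, it has the form $y\omega_1+dy\wedge\omega_2$.
Hence, for $K$ large, $\omega(\phi y)$ lifts to $h_0\bar\cO\otimes_\cO\Omega^q_\cO$.
Let $T_\phi\omega\in\Omega_\cO^q$ be the image of a lift under $\mathrm{tr}_{\bar\cO/\cO}\otimes1$.

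An element of $h_0\bar\cO$ which is killed by a power of $h_0$ is nilpotent, and so has trace zero.
The same is true after any base change to a reduced ring.
Therefore $T_\phi\omega$ does not depend on the lift, and its formation commutes with restriction to faces, to $\{x=0\}$ and to $\{y_i=0\}$.
At the generic point it is the trace of a logarithmic form from a finite \'etale algebra.
Hence $T_\phi\omega\in L_j^\zar(n)$.

\smallskip\noindent\textit{Surjectivity on homology.}
Let $\omega$ be a normalized cycle, and let $e$ be the idempotent of the good factor over $A_n^\hen$.
For $u=t_{n+1}$ we have $u\fm_n^N\subset\fm_{n+1}$.
So we can repeat the construction over $A_{n+1}^\hen$ with $\psi+u(eh_0^{-K}-\psi)$ in place of $\psi$.
We get an element of $L_j^\hen(n+1)$ whose faces $u=0$ and $u=1$ are $T_\phi\omega$ and $T_e\omega=\omega$, and whose other faces vanish.

\smallskip\noindent\textit{Injectivity on homology.}
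Let $\omega\in L_j^\zar(n)$ be a normalized cycle which bounds in $L_j^\hen$.
Then it is the only non-zero face of some $\omega'\in L_j^\hen(n+1)$.
Applying the trace operator to $\omega'$, we see that $T_\phi\omega$ bounds in $L_j^\zar$, where $\bar A$ and $\phi$ are obtained by restriction to this face.
It remains to compare $T_\phi\omega$ with $\omega$.

Let $\chi\in S[T]$ be the characteristic polynomial of $\phi$ and $d$ its degree.
Then $\chi\equiv(T-1)T^{d-1}\bmod\fm^N$.
So
\[
	\chi_u=(1-u)\chi+u(T-1)T^{d-1}
\]
has coefficients in $A_{n+1}^\zar\langle j-1\rangle$, and its roots at the maximal ideals are $0$ and $1$.
Hence $y\mapsto Ty$, $\chi_u(T)=0$, is a finite correspondence from $\Spec\cO_{n+1}^{\zar,j}$ to $\Spec\cO_n^{\zar,j}$.
Apply it to $\omega$, noting that the components with $T=0$ contribute zero.
We get an element of $L_j^\zar(n+1)$ whose faces $u=0$ and $u=1$ are $T_\phi\omega$ and $\omega$, and whose other faces vanish.
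\end{proof}

\begin{corollary}\label{cor:hensel}
The morphism $|L_0^\zar|\to|L_0^\hen|$ is a quasi-isomorphism.
\end{corollary}
\begin{proof}
The homology groups of $j\mapsto H^0\cF_{\nu_q}^{\star,j}(P)$ are coefficient systems, and they vanish on tame simplices by Lemma \ref{lem:tame} (ii).
By Theorem \ref{thm:subdivision}, the double complex with columns $|L_j^\star|$, $j\ge0$, has acyclic total complex for both $\star=\zar$ and $\star=\hen$.
The map between the two is a quasi-isomorphism on each column $j\ge1$ by Lemma \ref{lem:trace}, hence also on the column $j=0$.
\end{proof}

\subsection*{Passing to the completion}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
For a non-negatively graded $A_n$-module $E$, the map $A_n^\hen\otimes E\to\prod_wE_w$ is injective.
Indeed, this is Krull's theorem if $E$ is finitely generated, and it passes to filtered unions.
So a form on $\cO_n^{\hen,0}$ is determined by its expansion.
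Moreover, it lies in $\Lambda^\hen(n):=A_n^\hen\otimes\Lambda(n)$ if and only if its expansion lies in $\hat\Lambda(n)$.

The weights in the expansion of any form $\omega$ satisfy $N\lambda_i\le w+b$ for a constant $b$.
If $\omega$ is logarithmic and $(w,\lambda)$ occurs in it, then so does $(pw,p\lambda)$, because $C\omega=\omega$.
So we can take $b=0$, and $L_0^\hen(n)\subset\Lambda^\hen(n)$.

Let $Z^\hen\subset\Lambda^\hen$ and $\hat Z\subset\hat\Lambda$ be the closed forms.
We claim that the sequences
\[
	0\to L_0^\hen\to Z^\hen\xrightarrow{1-C}\Lambda^\hen\to0,\qquad 0\to\hat L\to\hat Z\xrightarrow{1-C}\hat\Lambda\to0
\]
are exact.
Since $R$ is local, $\Lambda(n)$ is a finite direct sum of modules $\mathfrak{a}\ell$.
Here $\mathfrak{a}\subset\fm_n$ is a monomial ideal, and $\ell$ is a product of logarithmic differentials of $x$, the $t_i$ and units of $R$.
For $a\in\mathfrak{a}A_n^\hen$, Hensel's lemma gives $a'\in\fm_nA_n^\hen$ with $a'^p-a'=a$.
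Then $a'$ is a unit multiple of $a$, and $(1-C)(a'^p\ell)=a\ell$.
The same argument applies to the completion, and the claim follows.

In each of $Z^\hen$, $\Lambda^\hen$, $\hat Z$ and $\hat\Lambda$, the forms whose weights all have $w\ge pN$ form a cubical subgroup.
It is contracted by multiplication by $t_{n+1}^p$.
The quotients by these subgroups are the same for the henselization and the completion.
Hence $|L_0^\hen|\simeq|\hat L|$, and Corollary \ref{cor:hensel} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{S:proof}

In this section, $R$ is a smooth $k$-algebra or one of its local rings.

\subsection*{De Rham--Witt forms of bounded degree}

We use the following facts about such rings from \cite[I, \S3]{Il79}, in particular 3.4, 3.11, 3.17 and 3.21 there.
\begin{enumerate}[(W1)]
\item The maps $p$, $F$ and $V$ are injective on $W\Omega^*$, and $p^a$ induces an injection $\Omega^*\to W_{a+1}\Omega^*$.
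\item We have $d^{-1}(p^sW\Omega^*)=F^sW\Omega^*$ and $W_s\Omega^*=W\Omega^*/(V^s+dV^s)$.
The projection $W\Omega^*/p^s\to W_s\Omega^*$ is a quasi-isomorphism.
\item Let $Z_j\Omega^i$ and $B_j\Omega^i$ be the domain and the kernel of $C^j$.
Then $F^j$ and $F^{j-1}d$ induce isomorphisms
\[
	W_{j+1}\Omega^i/VW_j\Omega^i\simeq Z_j\Omega^i,\qquad W_j\Omega^i/FW_{j+1}\Omega^i\simeq B_j\Omega^{i+1}.
\]
\end{enumerate}
We also use the structure of the de Rham--Witt complex of a polynomial ring \cite[Theorem B]{HM04}.
The complex $W_s\Omega^*_{B_n[x]}$ is graded by weights $(w,\lambda)$ with non-negative entries in $p^{1-s}\Z$.
The operator $F$ multiplies weights by $p$, and $V$ divides them by $p$.
For an integer $w>0$, the part of weight $w$ in $x$ is $[x]^w(W_s\Omega^*_{B_n}\oplus\dlog[x]\wedge W_s\Omega^{*-1}_{B_n})$.

\begin{notation}
For $\kappa>0$, let $W\Omega^*_{\le\kappa}(n)$ be the direct summand of $W\Omega^*_{B_n}$ on which all $\lambda_i\le\kappa$.
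It is cubical in $n$.
\end{notation}

\begin{proposition}\label{prop:bounded}
Let $s\ge0$ be minimal with $p^s\kappa\ge1$.
Then $|W\Omega^r_{\le\kappa}|\simeq(\tau^{\le r}W_s\Omega_R^*)[r]$, naturally in $R$.
\end{proposition}
\begin{proof}
If $\kappa\ge1$, then multiplication by $[t_{n+1}]$ contracts $|W\Omega^i_{\le\kappa}|$ for every $i$.
This settles the case $s=0$.
For $s\ge1$, put $K^*=W\Omega^*_{\le p^s\kappa}/p^s$.
By what we have just seen, each $|K^i|$ is acyclic.
By (W1) and (W2) there is an exact sequence
\[
	0\to W\Omega^i_{\le p^s\kappa}\xrightarrow{V^s}W\Omega^i_{\le\kappa}\xrightarrow{F^s}Z^i(K^*)\to0,
\]
and its first term is acyclic.
Hence
\[
	|W\Omega^r_{\le\kappa}|\simeq|Z^r(K^*)|\simeq|\tau^{\le r}K^*|[r].
\]
Since $F^sdV^s=d$, the same sequence identifies $H^i(K^*(n))$ with the part of $W_s\Omega^i_{B_n}$ on which all weights are $\le\kappa$.
As $\kappa<p^{1-s}$, only the weight zero occurs.
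So $W\Omega_R^*/p^s\to K^*(n)$ is a quasi-isomorphism for every $n$, and $|\tau^{\le r}K^*|\simeq\tau^{\le r}W_s\Omega_R^*$.
\end{proof}

\subsection*{The regulator}

The next lemma and construction are a version of Bloch's description of the de Rham--Witt complex by curves on $K$-theory \cite{Bl77}.
We put
\[
	\mathcal{W}(n):=\prod_{p\nmid w}W\Omega^r_{\le w/N}(n).
\]

\begin{lemma}\label{lem:curves}
For $p\nmid w$, the map $\alpha\mapsto\sum_{j\ge0}F^jd(\alpha[x]^w)$ is an isomorphism from $W\Omega^r_{B_n}/p$ onto the group of closed and $C$-invariant formal $q$-forms on $B_n[[x]]$ whose weights in $x$ lie in $\{w,wp,wp^2,\dotsc\}$.
These maps induce an isomorphism $\mathcal{W}(n)/p\simeq\hat L(n)$.
\end{lemma}
\begin{proof}
A form $\sum_jx^{wp^j}(a_j+w\dlog x\wedge b_j)$ is closed and $C$-invariant if and only if $a_0=db_0$ and, for $j\ge1$, the forms $a_j,b_j$ are closed with $Ca_j=a_{j-1}$ and $Cb_j=b_{j-1}$.
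So the target is the limit of the groups
\[
	G_j=\{(a,b)\in Z_j\Omega^{r+1}\oplus Z_j\Omega^r: C^ja=dC^jb\}.
\]
By (W1), the source is the limit of the groups $W_{j+1}\Omega^r/p$.
The map is the limit of the maps $\alpha\mapsto(F^jd\alpha,F^j\alpha)$, and we check that each of them is bijective.
This is clear for $j=0$.
Let $j\ge1$.

Given $(a,b)\in G_j$, use (W3) to choose $\alpha$ with $F^j\alpha=b$.
Then $a-F^jd\alpha$ lies in $B_j\Omega^{r+1}$, so it equals $F^{j-1}d\beta$ for some $\beta$, and $\alpha+V\beta$ maps to $(a,b)$.
Conversely, if $\alpha$ maps to zero, then $\alpha=V\beta$ with $F^{j-1}d\beta=0$.
So $\beta$ is in the image of $F$, and $\alpha$ is divisible by $p$.
The last assertion follows by comparing weights.
\end{proof}

\begin{construction}
Let $\cF_\cK(n)$ be the cone of
\[
	R\Gamma(B_n[x],\cK_q)\to R\Gamma((1+\fm_n)^{-1}B_n[x],\cK_q).
\]
For local $R$, this is $\cF^{\zar,0}_{\cK_q}(Q^n)$.
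An element of $H^0\cF_\cK(n)$ is a section of $\cK_q$ over some $B_n[x,1/g]$ which vanishes on $\{x=0\}$.
Its logarithmic differential $\omega\in W\Omega^q_{B_n[x,1/g]}$ is closed and fixed by $F$.
Expand $\omega$ in weights in $x$.
For an integer $w$ prime to $p$, the component $\omega_w$ is closed, so $\omega_w=d(\alpha_w[x]^w)$ for a unique $\alpha_w\in W\Omega^r_{B_n}$.
Moreover, $\omega_{wp^j}=F^j\omega_w$.
We call $(\alpha_w)_w$ the \textit{regulator} of the element.
\end{construction}

\begin{lemma}\label{lem:regulator}
The regulator is a morphism of cubical groups $H^0\cF_\cK\to\mathcal{W}$.
Modulo $p$, Lemma \ref{lem:curves} identifies it with the expansion of the logarithmic differential.
\end{lemma}
\begin{proof}
Only the bound on weights needs a proof.
Let $\beta$ be a component of $\alpha_w$ of weight $\lambda$, with $N\lambda_i>w$ for some $i$.
The weights $(w',\lambda')$ of $[g]^{-1}$ satisfy $N\lambda'_i\le w'$.
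So for fixed $a$, the quantity $N\lambda'_i-w'$ is bounded above on the weights of the image of $\omega$ in $W_{a+1}\Omega^q$.
Hence $F^jd(\beta[x]^w)$ vanishes in $W_{a+1}\Omega^q$ for $j\gg0$.
Suppose that $\beta=p^a\beta'$.
By (W1), $F^jd(\beta'[x]^w)$ vanishes in $\Omega^q$ for $j\gg0$, and then for all $j$ by applying $C$.
By Lemma \ref{lem:curves}, $\beta'$ is divisible by $p$.
By induction on $a$, we get $\beta=0$.
\end{proof}

\subsection*{End of the proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
The morphism $\Z(q)[q]\to\cK_q$ and the regulator give morphisms
\begin{equation}\label{eq:zigzag}
	|M|[-r]\to|\cF_\cK|\leftarrow|H^0\cF_\cK|\to|\mathcal{W}|
\end{equation}
of presheaves of complexes on the affine open subsets of $\Spec R$.
By Theorem \ref{thm:moving}, the left end is $z^q(X|D,\bullet)[-r]$.
By Proposition \ref{prop:bounded}, the right end is $\bigoplus_w(\tau^{\le r}W_{s(w)}\Omega^*_R)[r]$.
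In particular, the stalks of all four terms are given, up to quasi-isomorphism, by the same constructions for the local rings of $R$.

We claim that, for local $R$, the three arrows are quasi-isomorphisms modulo $p$.
For the first one, this follows from $\Z(q)/p\simeq\nu_q[-q]$.
For $i\ge1$, the kernel and the cokernel of $p$ on $H^i\cF^{\zar,0}_{\cK_q}$ are coefficient systems, and they vanish on tame simplices by Lemma \ref{lem:tame} (i).
So their cubical complexes are acyclic by Theorem \ref{thm:subdivision}.
Since $H^i\cF_\cK=0$ for $i>q$ by the Gersten resolution, this proves the claim for the second arrow.
It also shows, by the exact sequence
\[
	0\to(H^0\cF_\cK)/p\to L_0^\zar\to(H^1\cF_\cK)[p]\to0,
\]
that $|H^0\cF_\cK|/p\simeq|L_0^\zar|$.
Neither $H^0\cF_\cK$ nor $\mathcal{W}$ has $p$-torsion.
So the claim for the third arrow follows from Lemma \ref{lem:regulator} and Theorem \ref{thm:formal}.

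Now sheafify \eqref{eq:zigzag} for the Zariski topology and apply $-\otimes^L\mathbb{Q}_p/\Z_p[-1]$.
All arrows become quasi-isomorphisms.
The two ends are unchanged, because their homology is $p$-primary torsion; for the left end this is Proposition \ref{prop:witt}.
Finally, the homology presheaves of both ends are quasi-coherent modules over truncated Witt vectors, by Proposition \ref{prop:witt} and by the isomorphism $H^i(W_s\Omega^*)\simeq W_s\Omega^i$ given by (W2).
So they have no higher cohomology on $\Spec R$, and taking hypercohomology recovers the two complexes themselves.
\end{proof}

\section{Applications}

\subsection*{Additive higher Chow groups and topological Hochschild homology}

\begin{corollary}\label{cor:groups}
Let $R$ be a smooth $k$-algebra or any field of characteristic $p$.
Then
\[
	\CH^{r+1}(X|D,n)\simeq
	\begin{cases}
		\WW_m\Omega_R^{2r-n}&\text{if }r\le n\le2r,\\
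		0&\text{otherwise.}
	\end{cases}
\]
\end{corollary}
\begin{proof}
We have $H^i(W_s\Omega^*_R)\simeq W_s\Omega^i_R$ by (W2), and $\WW_m\Omega_R^i\simeq\bigoplus_wW_{s(w)}\Omega^i_R$ is the $p$-typical decomposition.
A field is a filtered union of function fields of smooth $\mathbb{F}_p$-schemes, and both sides commute with the colimits involved.
\end{proof}

\begin{theorem}
For a smooth $k$-algebra $R$, there are isomorphisms
\[
	\bigoplus_q\CH^q(X|D,n)\simeq\bigoplus_{1\le w\le m,\ p\nmid w}\TR_n^{s(w)}(R;p).
\]
For $m=1$, the right side is $\THH_n(R)$, and $z^{r+1}(X|D,\bullet)\simeq\mathrm{gr}^r\THH(R)$ for the Bhatt--Morrow--Scholze filtration.
\end{theorem}
\begin{proof}
There are no cycles of codimension zero.
By \cite[Theorem B]{He96}, we have $\TR^s_n(R;p)\simeq\bigoplus_{j\ge0}W_s\Omega_R^{n-2j}$.
So the first assertion is Corollary \ref{cor:groups} with $r=n-j$.
The second follows from Theorem \ref{mainthm} and the isomorphism $\mathrm{gr}^r\THH(R)\simeq(\tau^{\le r}\Omega_R^*)[2r]$ of \cite[\S8]{BMS19}.
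\end{proof}

\begin{example}
Let $R=\mathbb{F}_p$ and $m=r=1$, so that $\CH^2(X|D,2)\simeq\THH_2(\mathbb{F}_p)\simeq\mathbb{F}_p$.
The symbol $\{1-tx^p,x\}$ lies in $H^0\cF_\cK(1)$.
It is a normalized cycle, because $\{1-x^p,x\}=p\{1-x,x\}=0$.
Its logarithmic differential begins with $x^p\dlog x\wedge dt$, so $F\alpha_1$ reduces to $dt$.
The isomorphism of Proposition \ref{prop:bounded} sends this class to $\pm(t|_{t=1}-t|_{t=0})=\pm1$.
Thus this symbol represents the B\"okstedt element, up to a unit.
\end{example}

\subsection*{Crystalline cohomology}

\begin{corollary}
Let $Y$ be a smooth $k$-scheme, and let $\mathcal{Z}^{r+1}$ be the complex of Zariski sheaves on $Y$ associated to $\Spec R\mapsto z^{r+1}(X|D,\bullet)$.
If $i\le r$ or $r\ge\dim Y$, then
\[
	\mathbb{H}^{i-2r}(Y,\mathcal{Z}^{r+1})\simeq\bigoplus_{1\le w\le m,\ p\nmid w}H^i_{\mathrm{crys}}(Y/W_{s(w)}(k)).
\]
\end{corollary}
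\begin{proof}
The morphisms in \eqref{eq:zigzag} are functorial in the affine open subset.
So Theorem \ref{mainthm} holds for complexes of sheaves on $Y$, and $W_s\Omega^*_Y$ computes crystalline cohomology \cite[II, 1.4]{Il79}.
\end{proof}

\subsection*{Relative $K$-theory at a fixed modulus}

\begin{theorem}\label{thm:nospectral}
Let $R=k$ be a finite field and $m,r\ge1$.
Then $\bigoplus_q\CH^q(X|D,2r)$ has order $|k|^m$, whereas $K_{2r}(X,D)$ has order $|k|^{(r+1)m}$.
Consequently, there is no spectral sequence $\CH^q(X|D,n)\Rightarrow K_n(X,D)$.
\end{theorem}
\begin{proof}
The first group is $\WW_m(k)$ by Corollary \ref{cor:groups}.
The second is $K_{2r+1}(k[x]/x^N,(x))$, which is isomorphic to $\WW_{(r+1)N}(k)/V_N\WW_{r+1}(k)$ by \cite[Theorem A]{HM97}.
\end{proof}

\end{document}
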